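\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{prop}{Proposition}
\newtheorem{coroll}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\BS}{\mathbf S}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{The length spectrum of Brownian surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lengths of the primitive closed geodesics of the Brownian surface of genus $g$ as $g$
tends to infinity. After multiplication by $(80g)^{1/4}$ they are shown to converge to the Poisson
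process of intensity $(\cosh x-1)\,dx/x$, which Mirzakhani and Petri found for random hyperbolic
surfaces. This proves a conjecture of Budd and Lions and gives the limit law of the systole. From
Tutte's equation we derive a recurrence for quadrangulations with tight boundaries. Its scaling
limit is governed by the quadratic recurrence that counts $BCI(2)$ lambda-terms. The linearization
used for these terms by Bodini, Gardy, Gittenberger and Jacquot then shows that short curves are
unlikely to separate the surface.
\end{abstract}

\section{Introduction}

Brownian surfaces are the basic models of random metrics on closed orientable surfaces. The
Brownian surface $\BS_g$ of genus $g$ and unit area is the limit, as $N\to\infty$, of a uniform
bipartite quadrangulation of genus $g$ with $N$ faces whose graph distance is multiplied by
$(9/(8N))^{1/4}$ (see \cite{Bet,BM}). It is a fractal geodesic space homeomorphic to the
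$g$-holed torus. This paper deals with its short closed geodesics when $g$ is large.

The \emph{length} $|\gamma|$ of a free homotopy class $\gamma$ of closed curves is the least length
of a curve in that class. A class is \emph{primitive} if it is neither trivial nor a proper power.
The \emph{length spectrum} $\Xi(X)$ of a surface $X$ is the multiset of the lengths of its
primitive classes, where $\gamma$ and $\gamma^{-1}$ count as one class. Its least element is the
\emph{systole} $\sys(X)$. Let $\mathcal P$ be the Poisson point process on $[0,\infty)$ with
intensity
\[
\mu(dx)=\frac{\cosh x-1}{x}\,dx .
\]
Budd and Lions \cite[Conjecture~1.7]{BL} conjectured that
\begin{equation}\label{conj}
(80g)^{1/4}\,\Xi(\BS_g)\longrightarrow\mathcal P\qquad\mbox{in distribution, as } g\to\infty .
\end{equation}
(As in the theorem of theirs which motivates the conjecture, only primitive geodesics are counted.)
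Our aim is to prove \eqref{conj}. This is done in Theorem~\ref{main}.

The main tool comes from the enumeration of lambda-terms. Bodini, Gardy, Gittenberger and Jacquot
\cite{BGGJ} decomposed $BCI(p)$-terms at the root and obtained a recurrence with two parts: a
linear one, for operations on a single term, and a quadratic one, for pairs of terms. Because of
the factorial growth of the solution, only the extremal terms of the Cauchy product matter, and the
recurrence may be linearized. In our problem the linear part describes curves that leave the surface
connected, and the quadratic part describes curves that separate it. This is more than an analogy:
the sequence which controls the weights of Brownian surfaces is exactly the counting sequence of
$BCI(2)$-terms.

We proceed as follows. Section~\ref{basic} fixes the notation and lists the results on maps that we
quote. In Section~\ref{gf} we derive a recurrence for the generating functions of quadrangulations
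with tight boundaries and find their scaling limit. Section~\ref{large} treats this limit for large
genus by linearization. In Section~\ref{cut} we cut and glue quadrangulations along shortest
curves, and in Section~\ref{spec} we obtain the length spectrum. The last section lists some
questions that remain.

The process $\mathcal P$ was discovered by Mirzakhani and Petri \cite{MP} for Weil--Petersson
random hyperbolic surfaces. It also appears for unicellular maps \cite{JL} and for metric maps
\cite{BGL}. The closest result to ours is that of Budd and Lions \cite{BL}. Using the tight volumes
of \cite{BZ}, they obtained $\mathcal P$ for the tight geodesics of hyperbolic surfaces with a
random number of cusps of order much larger than $g^3$, and they predicted the constant $80$ from
this. For Brownian surfaces themselves, Guitter \cite{Gu} studied short non-contractible loops in
genus one. To our knowledge, no limit law for the systole of $\BS_g$ as $g\to\infty$ was known.

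We follow the moment method of \cite{MP,BL}. The estimates in Section~\ref{large} are of the type
introduced for Weil--Petersson volumes in \cite{Mi,MZ}; see \cite{LX,Wa} for recent progress on
those volumes, which is not needed here. The enumeration relies on the work of Bouttier, Guitter
and Miermont \cite{BGM1,BGM2} on tight boundaries. The main new difficulty is that a homotopy class
in a quadrangulation typically has very many shortest representatives, which may touch themselves
and each other. So the integration formulas of the hyperbolic setting do not carry over. We replace
them by upper and lower bounds that agree as $g\to\infty$.

\section{Notation and basic facts}\label{basic}

A \emph{map} is a connected map on a closed oriented surface of genus $g$, with its vertices
properly coloured black and white. It has $n\ge0$ labelled faces called \emph{boundaries}, and all
other faces, the \emph{inner} ones, are quadrangles. The contour of a boundary need not be simple.
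A boundary of length $2\ell$ is \emph{rooted} by marking one of its $\ell$ white corners. A map
with $N$ inner faces has weight $t^N$. If $n=0$, the weight is $t^N/|\Aut|$.

Homotopy refers to the surface $\Sigma$ obtained by removing a small open disc from the inside of
each boundary face. We write $\nu=\nu(\Sigma)=2g-2+n$ for the negative of its Euler characteristic.
For $\nu>0$ we use freely that abelian subgroups of $\pi_1(\Sigma)$ are cyclic, that a primitive
element generates its own normalizer, and that non-contractible simple curves are primitive.
Lengths of classes are measured by closed walks. A \emph{cycle} is a closed walk without repeated
vertices.

The dual graph has a vertex in each inner face and an arc across each edge. These arcs end at dual
vertices or on $\partial\Sigma$, and they divide $\Sigma$ into discs, one for each vertex of the
map. A \emph{curve} is a closed curve that avoids the dual vertices and is transversal to the arcs.
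Its length is the number of crossings, and it traces a homotopic closed walk of that length. If we
cut $\Sigma$ along disjoint non-contractible simple curves, the discs are cut into discs. Hence the
pieces are again maps, and the original map is recovered by gluing them. For curves that run along
disjoint cycles this is the usual cutting of a map.

\begin{definition}
A boundary is \emph{tight} if its contour is a shortest closed walk in its class, and
\emph{strictly tight} if it is the only one. Consider maps with $g=0$ and $n=2$ whose first boundary
is rooted, and call the second boundary the \emph{mouth}. Such a map is
\begin{itemize}
\item a \emph{trumpet} if the mouth is strictly tight,
\item a \emph{band} if both boundaries are tight (they then have equal length).
\end{itemize}
\end{definition}

For a primitive class $\gamma$, the \emph{annular cover} is the cover of $\Sigma$ that corresponds
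to the subgroup $\langle\gamma\rangle$.

\begin{fact}\label{powers}
Let $\nu>0$, or let $\Sigma$ be an annulus. A closed walk in the annular cover splits into cycles,
each of winding number $0$ or $\pm1$. So if it winds $k$ times, its length is at least $k|\gamma|$,
and in case of equality it splits into $k$ cycles of length $|\gamma|$. Consequently, a shortest
closed walk in $\gamma$ lifts to a cycle in the annular cover and to bi-infinite geodesics in the
universal cover. Conversely, a closed walk whose lifts are geodesics is shortest in its class.
\end{fact}

Let $R=R(t)$ be the power series with $R=1+3tR^2$. The next fact is the bipartite case of the
annular formulas of \cite{BG,BGM1} and of the trumpet decomposition of \cite{BGM2}. To define
gluing, we choose once and for all a white corner on the mouth of each trumpet and each band.

\begin{fact}\label{trumpet}
Trumpets with first boundary of length $2k$ and mouth of length $2\ell$ have the generating function
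$\binom{2k}{k+\ell}R^{k-\ell}$. Bands with boundaries of length $2\ell$ have the generating function
$R^{2\ell}$. If $\nu>0$, every map with rooted boundaries arises in exactly one way by gluing a
trumpet, along its mouth, to each boundary of a map with rooted tight boundaries. The mouths are
shortest closed walks in their classes.
\end{fact}

In particular, a boundary which is not tight is parallel to a shorter \emph{simple} curve.

\begin{fact}[\cite{Bet,BM}]\label{limit}
Let $M_N$ be a uniform rooted bipartite quadrangulation of genus $g$ with $N$ faces. Then
$(9/(8N))^{1/4}M_N$ converges in distribution to $\BS_g$ in the Gromov--Hausdorff topology. Almost
surely $\BS_g$ is a geodesic space homeomorphic to the closed orientable surface of genus $g$.
\end{fact}

\section{The generating functions for maps with tight boundaries}\label{gf}

Let $Q_g(k_1,\dots,k_n)$ be the generating function of the maps of genus $g$ with rooted boundaries
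of lengths $2k_1,\dots,2k_n$. For $\nu>0$ let $T_g(\ell_1,\dots,\ell_n)$ be the analogous series
for tight boundaries, and put
\[
U_g(\ell_1,\dots,\ell_n)=R^{-\ell_1-\dots-\ell_n}\,T_g(\ell_1,\dots,\ell_n).
\]
For $g\ge2$ let $F_g(t)$ be the generating function of the maps without boundary. By
Fact~\ref{trumpet},
\begin{equation}\label{QU}
Q_g(k_1,\dots,k_n)=\sum_{\ell_1,\dots,\ell_n\ge1}U_g(\ell_1,\dots,\ell_n)
\prod_{i=1}^n\binom{2k_i}{k_i+\ell_i}R^{k_i}.
\end{equation}
The classical formula for planar maps with two boundaries is \eqref{QU} with
$U_0(a,b)=a\,\one_{a=b}$ (see \cite{Ey,BGM1}), and we take this as the definition of $U_0(a,b)$.

For a list $K$ of $n$ entries, $K_I$ is the sublist indexed by $I$, and $K^j$ is the list without
its $j$th entry. The symbol $\sum'$ denotes a sum over $g_1+g_2=g$ and $I\sqcup J=\{1,\dots,n\}$ in
which no factor has genus $0$ and only one boundary. We write $y_+=\max(y,0)$.

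\begin{prop}\label{rec}
Let $\sigma=1-6tR=\sqrt{1-12t}$, $K=(\ell_1,\dots,\ell_n)$ and $2g-1+n>0$. With $U_g(0,K)=0$ we have,
for $\ell\ge1$,
\begin{equation}\label{eqrec}
\sigma U_g(\ell,K)-tR\bigl(U_g(\ell+1,K)-2U_g(\ell,K)+U_g(\ell-1,K)\bigr)=\frac{S(\ell)}R,
\end{equation}
where
\begin{align*}
S(\ell)={}&\sum_{j=1}^n\ell_j\sum_{a\ge1}\bigl((\ell+\ell_j-a)_+-(|\ell-\ell_j|-a)_+\bigr)U_g(a,K^j)\\
&+\sum_{a,b\ge1}(\ell-a-b)_+\Bigl(U_{g-1}(a,b,K)+{\sum}'U_{g_1}(a,K_I)U_{g_2}(b,K_J)\Bigr).
\end{align*}
\end{prop}

\begin{proof}
Remove the root edge of the first boundary. Its other side is an inner face, another boundary, or
the same boundary. This gives Tutte's equation \cite{Tu,Ey}: for $k\ge0$ and $H=(k_1,\dots,k_n)$,
\begin{align*}
Q_g(k+1,H)={}&tQ_g(k+2,H)+\sum_jk_jQ_g(k+k_j,H^j)\\
&+\sum_{a+b=k}\Bigl(Q_{g-1}(a,b,H)+\sum_{\substack{g_1+g_2=g\\ I\sqcup J}}
Q_{g_1}(a,H_I)Q_{g_2}(b,H_J)\Bigr).
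\end{align*}
Here $Q_0(0)=1$, and all other terms with an argument $0$ vanish. Multiply by $x^{-k-1}$, sum over
$k$, and substitute $x=x(z)=R(z+2+1/z)$. With $\Delta=R(1/z-z)=\sqrt{x(x-4R)}$ we have
\[
\sum_k\binom{2k}{k+\ell}R^kx^{-k-1}=\frac{z^\ell}{\Delta},\qquad
x\Bigl(1-tx-2\sum_kQ_0(k)x^{-k-1}\Bigr)=(1-2tR-tx)\,\Delta .
\]
The second identity is the well-known solution for planar quadrangulations with one boundary
\cite{Ey}. Move the two terms that contain a factor $Q_0(\cdot)$ to the left-hand side.

By \eqref{QU}, in each argument $Q_g$ is the linear form on polynomials in $x=x(y)$ which sends
$x^k$ to $\sum_{\ell\ge1}U_g(\ell)\,[y^\ell]x(y)^k$. So we pass from $H$ to $K$ by replacing
$x^{k_j}$ with the polynomial $y^{\ell_j}+y^{-\ell_j}$. Up to a term that does not depend on $z$,
the left-hand side becomes
\[
\bigl(\sigma-tR(z-2+1/z)\bigr)\sum_{\ell\ge1}U_g(\ell,K)z^\ell .
\]
We now extract the coefficient of $z^\ell$. The remaining terms of the sum over $a+b=k$ carry the
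factor $x/\Delta^2=z/(R(1-z)^2)$, and they give the second line of $S(\ell)/R$. For the sum over $j$
use
\[
[z^\ell]\frac1{x(z)-x(y)}=\frac{y^\ell-y^{-\ell}}{R(y-1/y)} .
\]
It shows that the $j$th term is the linear form $Q_g(\cdot,K^j)$ applied to
\[
\frac{y^\ell-y^{-\ell}}{R(y-1/y)}\cdot x\frac{d}{dx}\bigl(y^{\ell_j}+y^{-\ell_j}\bigr)
=\frac{\ell_j}R\,\frac{(y^\ell-y^{-\ell})(y^{\ell_j}-y^{-\ell_j})}{y-2+1/y}.
\]
Since $(y^p-2+y^{-p})/(y-2+1/y)=\sum_{a\in\mathbb Z}(p-|a|)_+y^a$, this gives the first line.
\end{proof}

The right-hand side of \eqref{eqrec} has the same shape as Norbury's recursion for lattice points
in moduli space \cite{No}. The scaling limit is expressed by the intersection numbers
$\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g$ of $\psi$-classes. For $\nu>0$ and
$m=3g-3+n-\sum d_i\ge0$ put
\[
[d_1,\dots,d_n]_g=\frac{3^m}{m!}\,\langle\tau_{d_1}\cdots\tau_{d_n}\tau_2^m\rangle_g
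\prod_{i=1}^n(2d_i+1)!!\;\ge0,
\]
and let the bracket be $0$ in all other cases. Define
\[
V_{g,n}(x_1,\dots,x_n)=\sum_{d_1,\dots,d_n\ge0}[d_1,\dots,d_n]_g\prod_{i=1}^n\frac{x_i^{2d_i}}{(2d_i+1)!},
\qquad v_{g,n}=V_{g,n}(0,\dots,0).
\]
For example, $V_{0,3}=1$ and $V_{1,1}(x)=1/8+x^2/48$. The Witten--Kontsevich theorem \cite{Wi,Ko},
in the form given in \cite{DVV}, says that for $D=(d_1,\dots,d_n)$ and $2g-1+n\ge2$,
\begin{align}
[d,D]_g-[d+1,D]_g={}&\sum_j(2d_j+1)[d+d_j-1,D^j]_g\nonumber\\
&+\frac12\sum_{a+b=d-2}\Bigl([a,b,D]_{g-1}+{\sum}'[a,D_I]_{g_1}[b,D_J]_{g_2}\Bigr).\label{dvv}
\end{align}
The term $[d+1,D]_g$ collects the contributions of the insertions $\tau_2$. The string and dilaton
equations give
$\langle\tau_0^{n+1}\tau_2^{m+1}\rangle_g=(m+1)(\nu+m)\langle\tau_0^n\tau_2^m\rangle_g$, that is,
\begin{equation}\label{addn}
v_{g,n+1}=3(5g-5+2n)\,v_{g,n}.
\end{equation}

From now on $0<t<1/12$, and we use the parameters
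\[
\eps=\sqrt{6\sigma}=\bigl(36(1-12t)\bigr)^{1/4},\qquad h=\sigma\eps^3=\eps^5/6 .
\]
The letter $x_i$ stands for $\eps\ell_i$.

\begin{prop}\label{scaling}
Fix $g$ and $n\ge1$ with $\nu>0$. The series $T_g$ converges for $t<1/12$. As $\eps\to0$,
\[
U_g(\ell_1,\dots,\ell_n)=h^{-\nu}x_1\cdots x_n\bigl(V_{g,n}(x_1,\dots,x_n)+o(1)\bigr),
\]
uniformly for bounded $x_1,\dots,x_n$. For $g\ge2$ we have $F_g(t)\sim h^{2-2g}v_{g,0}$.
\end{prop}

\begin{proof}
We use induction on $\nu$, in the notation of Proposition~\ref{rec}. Equation \eqref{eqrec} has a
unique solution in formal power series in $t$. For complex $|t|<1/12$ we have $R\ne0$ and
$|tR|<1/6$, so $2|tR|<|1-4tR|$. Therefore iterating \eqref{eqrec} converges. By induction $U_g$ is
analytic in this disc and grows polynomially in the $\ell_i$, locally uniformly in $t$. This proves
the convergence of $T_g$. For real $t$ the solution is
\begin{equation}\label{green}
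U_g(\ell,K)=\sum_{m\ge1}G(\ell,m)\frac{S(m)}R,\qquad
G(\ell,m)=\frac{z_0^{|\ell-m|}-z_0^{\ell+m}}{tR\,(1/z_0-z_0)},
\end{equation}
where $z_0\in(0,1)$ solves $tR(z_0-2+1/z_0)=\sigma$. As $\eps\to0$ we have $R\to2$, $tR\to1/6$ and
$z_0=1-\eps+O(\eps^2)$.

Write $u_g=x_1\cdots x_nV_{g,n}$ for the claimed limit of $h^\nu U_g$. We include in the induction
the bound $h^\nu U_g\le C\prod x_i(1+x_i)^C$ for $\eps\le1$. Let
\[
\kappa(x,y,a)=(x+y-a)_++(x-y-a)_+-(y-x-a)_+ .
\]
If $\nu\ge2$, the terms of $S$ with a factor $U_0(b,\ell_j)$ combine with the first line of $S$ into
$\sum_j\ell_j\sum_a\kappa(\ell,\ell_j,a)U_g(a,K^j)$. All sums are then Riemann sums. So when
$\eps\ell\to x$ and $\eps K\to X=(x_1,\dots,x_n)$, the quantity $h^\nu S(\ell)/\sigma$ tends to
\begin{align*}
s(x)={}&\sum_jx_j\int_0^\infty\kappa(x,x_j,a)\,u_g(a,X^j)\,da\\
&+\iint_{a,b>0}(x-a-b)_+\Bigl(u_{g-1}(a,b,X)+{\sum}'u_{g_1}(a,X_I)u_{g_2}(b,X_J)\Bigr)da\,db,
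\end{align*}
where now only factors with $\nu>0$ occur. The convergence persists after division by
$x_1\cdots x_n$, also when some $x_j$ tend to $0$, and the quotient is polynomially bounded. For
$\nu=1$ we find directly $S(\ell)=2\ell\ell_1\ell_2$ in genus $0$, and
$S(\ell)=\sum_aa(\ell-2a)_+$ in genus $1$. So $s(x)=2xx_1x_2$ and $s(x)=x^3/24$, respectively.

Integrating monomials shows that \eqref{dvv} is equivalent to
$2(1-\partial_x^2)u_g(x,X)=s(x)$. This identity also holds in the two cases with $\nu=1$. Since $u_g$
is a polynomial vanishing at $x=0$, it follows that
\[
u_g(x,X)=\int_0^\infty\frac{e^{-|x-y|}-e^{-x-y}}2\cdot\frac{s(y)}2\,dy .
\]
On the other hand, when $\eps\ell\to x$ and $\eps m\to y>0$,
\[
\frac{\sigma G(\ell,m)}{\eps\cdot\eps\ell}\longrightarrow\frac{e^{-|x-y|}-e^{-x-y}}{2x},
\]
where the limit is read as $e^{-y}$ for $x=0$. The left-hand side is at most
$Ce^{-c\eps|\ell-m|}$. So \eqref{green} and dominated convergence complete the induction.

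Finally, marking a white corner of a face gives
\[
2F_g'(t)=Q_g(2)=R^2\bigl(4U_g(1)+U_g(2)\bigr)\sim24\,\eps h^{1-2g}v_{g,1}.
\]
Integration with $dt=-\eps^3d\eps/108$ yields $F_g\sim h^{2-2g}v_{g,1}/(15(g-1))$, and
\eqref{addn} finishes the proof.
\end{proof}

\begin{remark}
We have $v_{2,0}=21/160$, so $F_2\sim\frac7{11520}(1-12t)^{-5/2}$. This agrees with the known
constant $t_2=7/(4320\sqrt\pi)$ in the asymptotic number of rooted maps of genus two.
\end{remark}

\section{The asymptotic behaviour for large genus}\label{large}

The first KdV equation \cite{Wi,Ko} (compare \cite[(Ia)]{MZ}) reads, for $g\ge1$,
\[
[0,1]_g=\frac14v_{g-1,4}+\frac32\sum_{j=1}^{g-1}v_{j,2}\,v_{g-j,2},
\]
and $[0,1]_g=v_{g,2}$ by \eqref{dvv}. Put $v_{g,2}=\frac23\left(\frac98\right)^g\phi_g$. Using
\eqref{addn} we obtain $\phi_1=1$ and
\begin{equation}\label{bci}
\phi_g=2\bigl(25(g-1)^2-1\bigr)\phi_{g-1}+\sum_{j=1}^{g-1}\phi_j\phi_{g-j}\qquad(g\ge2).
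\end{equation}
This is the coefficient form of the differential equation for $BCI(2)$-terms in
\cite[Proposition~1]{BGGJ}. Thus $\phi_g=1,49,9800,\dots$ is the number of closed lambda-terms with
$g$ abstractions, each binding two variables. Up to scaling, \eqref{bci} is also the Painlev\'e~I
recurrence (see \cite{GIKM}). The next lemma is the linearization of \cite{BGGJ} for $p=2$. We
include a short proof.

\begin{lemma}\label{lin}
The sequence $b_g=\phi_g/(50^{g-1}(g-1)!^2)$ converges to a positive limit.
\end{lemma}

\begin{proof}
By \eqref{bci},
\[
b_g=\Bigl(1-\frac1{25(g-1)^2}\Bigr)b_{g-1}
+\frac1{50(g-1)^2}\sum_{j=1}^{g-1}\binom{g-2}{j-1}^{-2}b_jb_{g-j}.
\]
The two extremal binomial coefficients equal $1$ and the others are at least $g-2$. So their inverse
squares sum to at most $9/4$. If $b_1,\dots,b_{g-1}\le2$, then $b_g\le1+\frac9{50}\sum k^{-2}<2$.
Hence $b_g\le2$ for all $g$, and $b_g-b_{g-1}=O(g^{-2})$. Dropping the quadratic term gives
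$b_g\ge\prod_{k\ge1}(1-1/(25k^2))>0$.
\end{proof}

\begin{lemma}\label{prod}
There is a constant $A>1$ such that the following statements hold.
\begin{itemize}
\item[(a)] If $\nu=2g-2+n>0$, then $v_{g,n}/\bigl((15/4)^\nu\,\Gamma(\nu-\frac12)\bigr)$ lies between
$A^{-n-1}$ and $A^{n+1}$.
\item[(b)] For fixed $r$ we have $v_{g-r,2r}/v_{g,0}\to4^r$ as $g\to\infty$.
\item[(c)] Let $q\ge2$ and $n_1,\dots,n_q\ge1$. Summing over all $g_1,\dots,g_q$ for which the
numbers $2g_i-2+n_i$ are positive and have sum $\nu$, we have
\[
\sum\prod_{i=1}^qv_{g_i,n_i}\le C_q\,A^{n_1+\dots+n_q}\,(15/4)^\nu\,\Gamma(\nu-\tfrac32).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $n=2$, part (a) follows from Lemma~\ref{lin} and Stirling's formula. In genus $0$ we start from
$v_{0,3}=1$. The factor in \eqref{addn} lies between $6(\nu-\frac12)$ and $15(\nu-\frac12)$, which
gives (a) for all $n$. Part (b) follows from \eqref{addn} and $v_{g,2}/v_{g-1,2}\sim225g^2/4$.

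For (c), consider $\sum_{j=1}^{\nu-1}\Gamma(j-\frac12)\Gamma(\nu-j-\frac12)$. The two extremal terms
equal $\Gamma(\frac12)\Gamma(\nu-\frac32)$. By log-convexity each of the others is at most
$\Gamma(\frac32)\Gamma(\nu-\frac52)$. So the sum is $O(\Gamma(\nu-\frac32))$. Apply (a) and use this
estimate $q-1$ times.
\end{proof}

By (a) and (c), splitting a surface into several pieces costs a factor of order $1/g$.

\begin{lemma}\label{sinh}
For $x_i\ge0$ we have $1\le V_{g,n}(x_1,\dots,x_n)/v_{g,n}\le\prod_i\sinh(x_i)/x_i$. For fixed $n$
and $g\to\infty$, the quotient tends to the upper bound, uniformly for bounded $x_i$.
\end{lemma}

\begin{proof}
The right-hand side of \eqref{dvv} is non-negative. So the brackets decrease in each entry, and
$0\le[D]_g\le v_{g,n}$; for $\nu=1$ this is seen directly. This gives the two bounds. For fixed $d$
and $D$, the right-hand side of \eqref{dvv} is therefore at most a constant times
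\[
v_{g,n}+v_{g-1,n+2}+{\sum}'v_{g_1,|I|+1}\,v_{g_2,|J|+1}.
\]
By Lemma~\ref{prod} this is $O(v_{g,n+1}/g)$. Hence $[D]_g/v_{g,n}\to1$ for every fixed $D$, and
dominated convergence applies.
\end{proof}

\section{Cutting and gluing along shortest curves}\label{cut}

When a map is cut along a shortest curve, the band between the extreme shortest curves must be
assigned to one side only. We therefore want one side to be strictly tight. The first lemma shows
that this can be achieved by moving simple curves. Its proof adapts the exchange argument of
Freedman, Hass and Scott \cite{FHS}.

\begin{lemma}\label{push}
Let $b$ be a boundary of a map with $\nu>0$ which is tight but not strictly tight. Then there is a
simple curve of the same length which, together with $b$, bounds an annulus containing at least one
inner face.
\end{lemma}

\begin{proof}
In the annular cover, $b$ lifts to a cycle $\hat b$, and the other shortest closed walks lift to
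cycles $w\ne\hat b$. Choose $w$ such that the region $\Lambda$ between $\hat b$ and $w$ has as few
faces as possible. If $w$ meets $\hat b$, then each excursion of $w$ from $\hat b$ is as long as the
segment it cuts off, by Fact~\ref{powers}. By minimality there is then only one excursion. So the
interior of $\Lambda$ is connected.

Let $\tilde\Lambda$ and $\tilde w$ be the lifts to the universal cover that are invariant under the
deck transformation $b$. Let $\tau\notin\langle b\rangle$ be another deck transformation. We claim
that $\tilde\Lambda$ and $\tau\tilde\Lambda$ have no face in common.

Suppose that $\tau\tilde w$ contains an edge interior to $\tilde\Lambda$. The geodesic
$\tau\tilde w$ does not stay at bounded distance from $\tilde w$ in either direction. So this edge
lies on a subpath of $\tau\tilde w$ inside $\tilde\Lambda$ with both ends on $\tilde w$. Substitute
this subpath for the corresponding segment of $\tilde w$, which has the same length. For some $k$ we
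get a closed walk in $\Lambda$ of winding number $k$ and length $k|b|$. By Fact~\ref{powers} it
splits into shortest cycles. The one through the given edge differs from $\hat b$ and encloses fewer
faces than $w$, a contradiction.

Thus the frontier of $\tau\tilde\Lambda$ does not enter the interior of $\tilde\Lambda$, and vice
versa. A common face would therefore lie in a common component $\Omega$ of the two interiors. The
group $\langle b\rangle$ permutes the components of the interior of $\tilde\Lambda$ transitively, so
some $\tau b^i$ would stabilize $\Omega$. But the stabilizer of $\Omega$ is trivial if $\Omega$ is
bounded, and it is $\langle b\rangle$ otherwise. This proves the claim.

All inner faces incident with a vertex or an edge of $\Lambda\setminus w$ belong to $\Lambda$. So
the claim implies that the open annulus between the boundary circle and $w$ projects injectively to
$\Sigma$. Pushing $w$ slightly into this annulus gives the required curve.
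\end{proof}

\begin{definition}
Let $B$ be a set of boundaries of a map with tight boundaries. The map is \emph{$B$-reduced} if the
members of $B$ are strictly tight and no edge has members of $B$ on both of its sides.
\end{definition}

\begin{lemma}\label{glue}
Let $X$ be a map with $\nu>0$ and tight boundaries, and let $B$ be a set of its boundaries. Let $M$
be obtained in one of two ways:
\begin{itemize}
\item[(i)] $X$ is $B$-reduced, and a band is glued along its mouth to each member of $B$;
\item[(ii)] the boundaries of $X$ are pairwise disjoint cycles, $X$ is $B$-reduced, and the members
of $B$ are glued in pairs to the remaining boundaries.
\end{itemize}
Then every boundary of $X$ is a shortest closed walk of its class in $M$. Moreover, each $b\in B$ is
determined by $M$ and by its class: in the annular cover of $M$, no shortest cycle has an edge
strictly on that side of $\hat b$ from which $X$ is attached to $b$.
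\end{lemma}

\begin{proof}
The boundaries of a band are cycles, so in case (i) the bands are simply inserted into faces of $X$.
In both cases the universal cover of $M$ consists of pieces attached to each other in a tree-like way
along lifts of glued boundaries, which we call lines. The pieces are copies of the universal cover
of $X$ and, in case (i), strips covering the bands.

By Fact~\ref{powers}, a line is a geodesic in both pieces adjacent to it. A walk that leaves a piece
through a line and comes back must return through the same line. By induction on the number of
pieces visited, such an excursion is at least as long as the segment of the line between its ends.
So the pieces are isometrically embedded, and the first assertion follows from Fact~\ref{powers}.

The annular cover of $M$ for $b$ consists of the annular cover $\hat X$ of $X$, of the part beyond
$\hat b$, and of simply connected parts attached to $\hat X$ along other lines. Let $w$ be a shortest
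cycle with an edge strictly on the side of $\hat X$. Then $w$ meets $\hat X$. Replace all its
excursions from $\hat X$ by segments of $\hat b$ or of the other lines. The result is a closed walk
in $\hat X$ of length at most $|b|$. By strict tightness it equals $\hat b$, and no excursion was
shortened. Hence the given edge lay on an excursion through another line, and that line shares an
edge with $\hat b$. This is excluded in both cases.
\end{proof}

In case (i) the map $M$ has tight boundaries and determines $X$ and the bands. So
Fact~\ref{trumpet} yields the following bound.

\begin{coroll}\label{reduced}
For $0<t<1/12$, the total weight of the $B$-reduced maps counted by $T_g(\ell_1,\dots,\ell_n)$ is at
most $T_g(\ell_1,\dots,\ell_n)\prod_{i\in B}R^{-2\ell_i}$.
\end{coroll}

Next we show that short curves rarely separate or meet. The word tangle is borrowed from \cite{MT}.

\begin{definition}
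A \emph{cut} is a family of disjoint simple curves which divides $\Sigma$ into two connected parts,
both with $\nu>0$, such that each curve has one part on either side. Its length is the total length
of the curves. A \emph{tangle} is a connected subgraph of the map whose fundamental group has a
non-cyclic image in $\pi_1(\Sigma)$.
\end{definition}

\begin{lemma}\label{tangle}
Let $\nu\ge2$.
\begin{itemize}
\item[(a)] If there is a tangle with $m$ edges, there is a cut of length at most $2m$.
\item[(b)] If there is no tangle with at most $2m$ edges, then the shortest closed walks in primitive
classes of length at most $m$ are cycles. Two of them are disjoint unless their classes are equal or
inverse.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a spanning tree of the tangle. Two of the fundamental loops do not commute in
$\pi_1(\Sigma)$. Let $Y_0$ be a thin neighbourhood of the tree and the two corresponding edges. Then
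$\nu(Y_0)=1$, and $\partial Y_0$ has length at most $2m$. No component of the complement is a disc,
since adding it to $Y_0$ would give an annulus. Some component $Z$ has $\nu(Z)>0$. The complement of
$Z$ is connected and has $\nu\ge1$. So the frontier of $Z$ is a cut.

(b) If such a walk in the class $\gamma$ visits a vertex twice, it splits into two non-empty loops.
They lie in a cyclic group containing $\gamma$, so they represent $\gamma^p$ and $\gamma^{1-p}$ for
some $p$. By Fact~\ref{powers} one of them has length at least $|\gamma|$, which is impossible. If
two such walks meet, their union has cyclic image, and both classes generate it.
\end{proof}

\begin{prop}\label{nocut}
Fix $n\ge0$ and $L>0$. There is a constant $C$ such that the following holds for all large $g$.
Among the maps of genus $g$ with $n$ rooted tight boundaries of given lengths $2\ell_i\le L/\eps$,
those with a cut of length at most $L/\eps$ carry a proportion at most $C/g+o(1)$ of the total
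weight. The term $o(1)$ refers to $\eps\to0$ and is uniform in the $\ell_i$.
\end{prop}

\begin{proof}
Given such a map, consider its cuts of minimal length. Each has a side $Z$ with $\nu(Z)\ge2$. Choose
the cut and this side so that $Z$ has as few inner faces as possible. Let $Y$ be the other side, and
let $B$ be the set of boundaries of $Z$ that come from the cut.

All boundaries of $Y$ and $Z$ are tight, since otherwise Fact~\ref{trumpet} would give a shorter
cut. By Lemma~\ref{push} the members of $B$ are strictly tight. Suppose that an edge of $Z$ has
members of $B$ on both sides. Its dual arc then runs from the cut to the cut without meeting a dual
vertex. Transfer a thin neighbourhood of this arc from $Z$ to $Y$. This shortens the frontier by $2$
and lowers $\nu(Z)$ by $1$. What remains of $Z$ has at most two components, and one of them, $Z'$,
has $\nu(Z')>0$. The complement of $Z'$ is connected, and its value of $\nu$ is at least $\nu(Y)$.
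So we have found a shorter cut, a contradiction. Hence $Z$ is $B$-reduced.

Let the cut have $k$ curves, of lengths $2m_1,\dots,2m_k$. They can be ordered and rooted in
$k!\,m_1\cdots m_k$ ways, automorphisms act freely on these choices, and the rooted pieces determine
the map. Put $\mathbf m=(m_1,\dots,m_k)$ and $K=(\ell_1,\dots,\ell_n)$. By Corollary~\ref{reduced} the
weight in question is at most
\[
R^{\ell_1+\dots+\ell_n}\sum_{k\ge1}\ \sum_{\substack{g_1+g_2=g+1-k\\ I\sqcup J}}\
\sum_{m_1+\dots+m_k\le L/(2\eps)}
\frac{U_{g_1}(\mathbf m,K_I)\,U_{g_2}(\mathbf m,K_J)}{k!\,m_1\cdots m_k},
\]
where both pieces have $\nu>0$. Observe that all factors $R^{m_i}$ have cancelled.

Divide by $T_g(K)$, or by $F_g$ if $n=0$, and apply Proposition~\ref{scaling}. The powers of $h$
cancel because $\nu$ is additive. The inner sum becomes an integral against
$y_1\cdots y_k\,dy_1\cdots dy_k$ over the simplex $y_1+\dots+y_k\le L/2$. By Lemma~\ref{sinh} the
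proportion is at most
\[
e^{(n+2)L/2}\sum_{k\ge1}\frac{(L/2)^{2k}}{k!\,(2k)!}
\sum_{\substack{g_1+g_2=g+1-k\\ I\sqcup J}}\frac{v_{g_1,k+|I|}\,v_{g_2,k+|J|}}{v_{g,n}}+o(1).
\]
By Lemma~\ref{prod} the inner sum is $O(A^{2k}/g)$, uniformly in $k$. The series over $k$ then
converges.
\end{proof}

\section{The length spectrum}\label{spec}

\subsection{Quadrangulations}

Let $M$ be a random map of genus $g\ge2$ without boundary, chosen with probability
$t^N/(|\Aut M|\,F_g(t))$. We write $\eps M$ for $M$ with all lengths multiplied by $\eps$. Fix $L>0$
and a continuous function $f:[0,\infty)\to[0,1]$ which vanishes outside $[0,L]$. Let $\mathcal E$ be
the event that $M$ has no tangle with at most $2L/\eps$ edges. Let
\[
\Theta_r=\sum f(\eps|\gamma_1|)\cdots f(\eps|\gamma_r|),
\]
where the sum runs over all ordered $r$-tuples of distinct unoriented primitive classes.

In this subsection $a\approx b$ means that $\limsup_{\eps\to0}|a-b|$ tends to $0$ as $g\to\infty$.

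\begin{prop}\label{moments}
We have $\PP(\mathcal E)\approx1$, and $\EE[\one_{\mathcal E}\Theta_r]\approx\left(\int f\,d\mu\right)^r$
for every $r\ge1$.
\end{prop}

\begin{proof}
The first statement follows from Lemma~\ref{tangle}(a) and Proposition~\ref{nocut}. For the second,
fix $\ell_1,\dots,\ell_r$ with $2\ell_i\le L/\eps$, and put $K=(\ell_1,\ell_1,\dots,\ell_r,\ell_r)$.
Let $W(K)$ be the total weight of the pairs consisting of a map in $\mathcal E$ and a tuple of
\emph{oriented} primitive classes $\gamma_i$ of lengths $2\ell_i$, distinct up to orientation. Then
\begin{equation}\label{theta}
\EE[\one_{\mathcal E}\Theta_r]=\frac1{2^rF_g}\sum_{\ell_1,\dots,\ell_r}W(K)\prod_{i=1}^rf(2\eps\ell_i).
\end{equation}
We compare $\ell_1\cdots\ell_rW(K)$ with $U_{g-r}(K)$.

\emph{Upper bound.} By Lemma~\ref{tangle}(b), any shortest representatives of the $\gamma_i$ are
disjoint cycles. Cutting along them gives maps with tight boundaries and $\nu>0$. Let $B$ be the set
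of boundaries that bound the pieces on the left of the cycles. If a member of $B$ is not strictly
tight, Lemma~\ref{push} allows us to move that cycle to the left across at least one face. The new
curve is again shortest, so it again traces a cycle disjoint from the others. This process stops,
because the closed lifts in the annular covers move monotonically and there are only finitely many
closed walks of each length. At the end the pieces are $B$-reduced.

Root the cycles, in $\ell_1\cdots\ell_r$ ways, and apply Corollary~\ref{reduced}. The tuples with
connected complement contribute at most
\[
R^{-2(\ell_1+\dots+\ell_r)}\,T_{g-r}(K)=U_{g-r}(K)
\]
to $\ell_1\cdots\ell_rW(K)$. The other tuples contribute at most a sum of products of $q\ge2$ series
$U_{g_i}$, one for each component. The number of ways to distribute the $2r$ boundaries among the
components depends only on $r$. By Proposition~\ref{scaling} and Lemmas~\ref{prod}
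and~\ref{sinh}, these tuples add $O(1/g)+o(1)$ to \eqref{theta}.

\emph{Lower bound.} Let $X'$ be a map counted by $T_{g-r}(K)$ with no cut of length at most
$(4r+4)L/\eps$. By Proposition~\ref{nocut} such maps carry a proportion $1-O(1/g)-o(1)$ of the
weight. Let $B$ consist of the first boundary of each pair. Split off bands at the members of $B$,
with as many faces as possible in total, and call the remainder $X$. By Lemma~\ref{push} the members
of $B$ are strictly tight in $X$.

A cut of $X$ is a cut of $X'$. So by Lemma~\ref{tangle} the map $X$ has no tangle with at most
$(2r+2)L/\eps$ edges, and its boundaries are pairwise disjoint cycles. In particular $X$ is
$B$-reduced. The bands have total weight $R^{2(\ell_1+\dots+\ell_r)}$. Hence the maps $X$ obtained
in this way have total weight at least $(1-O(1/g)-o(1))\,U_{g-r}(K)$.

Glue the boundaries of $X$ in pairs, root to root. This gives a map $M$ of genus $g$ with $r$
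disjoint, non-parallel cycles $c_i$. We orient them so that $X$ is attached to the members of $B$
from the left. By Lemma~\ref{glue}, $c_i$ is a shortest representative of its class and is determined
by that class. So different maps $X$ give different rooted pairs.

It remains to check that $M\in\mathcal E$. Let $H$ be a connected subgraph of $M$ with at most
$2L/\eps$ edges. The preimage of $H\cup c_1\cup\dots\cup c_r$ in $X$ has at most $(2r+2)L/\eps$
edges. So each of its components has cyclic image in $\pi_1(X)$. A component therefore contains at
most one boundary, and if it contains one, its image is generated by that boundary. It follows that
$H$ lies either in a single component without a boundary, or in the union of two components glued
along some $c_i$. In both cases $H$ has cyclic image. We conclude that
\[
\ell_1\cdots\ell_rW(K)\ge(1-O(1/g)-o(1))\,U_{g-r}(K).
\]

\emph{Evaluation.} Insert both bounds into \eqref{theta}. By Proposition~\ref{scaling},
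\[
\EE[\one_{\mathcal E}\Theta_r]\approx\frac1{2^r}\int_{[0,\infty)^r}
\frac{V_{g-r,2r}(x_1,x_1,\dots,x_r,x_r)}{v_{g,0}}\prod_{i=1}^rf(2x_i)\,x_i\,dx_i .
\]
By Lemmas~\ref{prod}(b) and~\ref{sinh}, the right-hand side tends, as $g\to\infty$, to
\[
\left(\int_0^\infty f(2x)\,\frac{2\sinh^2x}{x}\,dx\right)^r=\left(\int f\,d\mu\right)^r.\qedhere
\]
\end{proof}

For a surface $X$ put $\Pi(X)=\prod_{\xi\in\Xi(X)}(1-f(\xi))$.

\begin{coroll}\label{laplace}
We have $\EE\,\Pi(\eps M)\approx\exp(-\int f\,d\mu)$. Moreover, for every $\rho>0$,
\[
\limsup_{g\to\infty}\ \limsup_{\eps\to0}\ \PP(\sys(\eps M)\le\rho)\le\mu([0,2\rho]).
\]
\end{coroll}

\begin{proof}
By Bonferroni's inequalities, $\Pi(\eps M)$ lies between any two consecutive partial sums of
$\sum_{r\ge0}(-1)^r\Theta_r/r!$. Together with Proposition~\ref{moments} this gives the first
statement. For the second, take $r=1$ and a function $f$ that equals $1$ on $[0,\rho]$ and vanishes
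outside $[0,2\rho]$.
\end{proof}

\subsection{Brownian surfaces}

The length spectrum is stable under Gromov--Hausdorff convergence as long as the systole does not
collapse. This is a standard argument (compare \cite{SW}), which we give in the form needed here.

\begin{lemma}\label{stable}
Let $X$ be a compact geodesic space homeomorphic to a closed surface. Let $M_j$ be maps without
boundary and let $\eps_j\to0$. Suppose that $\eps_jM_j\to X$ in the Gromov--Hausdorff sense and that
$\sys(\eps_jM_j)>\rho>0$. Then for large $j$ there are isomorphisms $\pi_1(M_j)\to\pi_1(X)$ under
which the quotient of the lengths in $\eps_jM_j$ and in $X$ tends to $1$, uniformly over all
non-trivial classes.
\end{lemma}

\begin{proof}
Choose $\delta<\rho$ such that all loops in $X$ of diameter at most $\delta$ are contractible. In
both spaces, loops of length at most $\delta$ are then contractible. Take correspondences between
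$\eps_jM_j$ and $X$ with distortion $\eta_j\to0$.

Given a loop in one space, divide it into arcs of diameter (in $X$) or length (in $\eps_jM_j$) at
most $\delta/10$. Choose points in the other space that correspond to the division points, and join
consecutive ones by shortest paths. For large $j$, each of the following changes alters the result
only by loops of length less than $\delta$: refining the division, changing the chosen points or
paths, removing a backtrack, moving across a face of $M_j$, and moving across a cell of a finely
subdivided homotopy in $X$. So we obtain homomorphisms in both directions. They are inverse to each
other, since going there and back changes each arc by a contractible small loop.

A non-contractible loop of length $\ell$ can be divided into at most $20\ell/\delta$ such arcs, and
each arc is lengthened by at most $\eta_j$. So the transfer multiplies lengths by at most
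$1+20\eta_j/\delta$, in either direction.
\end{proof}

\begin{theorem}\label{main}
As $g\to\infty$, the point process $(80g)^{1/4}\,\Xi(\BS_g)$ converges in distribution, in the vague
topology on $[0,\infty)$, to the Poisson point process with intensity $(\cosh x-1)\,dx/x$.
\end{theorem}

\begin{proof}
Fix $g\ge2$ and put $\alpha=5(g-1)/2$. Let $N$ be the number of faces of the random map $M$. By
Proposition~\ref{scaling}, $F_g(t)$ is asymptotic to a constant times $(1-12t)^{-\alpha}$. Hence, for
$\theta\ge0$,
\[
\EE\,e^{-\theta(1-12t)N}=\frac{F_g(te^{-\theta(1-12t)})}{F_g(t)}\longrightarrow(1+\theta)^{-\alpha}
\qquad(t\to1/12).
\]
So $(1-12t)N$ converges to a Gamma variable $G_\alpha$ with parameter $\alpha$. Given $N$, the map
$M$ is a uniform rooted bipartite quadrangulation with its root forgotten. Since
$\eps^4\cdot8N/9=32(1-12t)N$, Fact~\ref{limit} shows that $\eps M$ converges in distribution to
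\[
X_g=(32\,G_\alpha)^{1/4}\,\BS_g,
\]
with $G_\alpha$ independent of $\BS_g$.

Take a sequence $\eps_j\to0$ with corresponding maps $M_j$. By Skorokhod's theorem we may assume that
the convergence is almost sure. Isomorphisms preserve conjugacy, inverses and primitivity. So
Lemma~\ref{stable} gives, for each $\rho>0$,
\[
\bigl(\Pi(\eps_jM_j)-\Pi(X_g)\bigr)\,\one_{\sys(\eps_jM_j)>\rho}\longrightarrow0
\qquad\mbox{almost surely.}
\]
By Corollary~\ref{laplace} it follows that
\[
\limsup_{g\to\infty}\Bigl|\EE\,\Pi(X_g)-\exp\Bigl(-\int f\,d\mu\Bigr)\Bigr|\le\mu([0,2\rho]),
\]
and the right-hand side tends to $0$ with $\rho$. As $f$ and $L$ were arbitrary, the Laplace
functional of $\Xi(X_g)$ converges to that of $\mathcal P$. Thus
$(32G_\alpha)^{1/4}\,\Xi(\BS_g)\to\mathcal P$ in distribution. Finally, $32G_\alpha/(80g)\to1$ in
probability, which completes the proof.
\end{proof}

\begin{coroll}
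For every $x\ge0$,
\[
\lim_{g\to\infty}\PP\bigl((80g)^{1/4}\sys(\BS_g)>x\bigr)=\exp\left(-\int_0^x\frac{\cosh y-1}{y}\,dy\right).
\]
\end{coroll}

\begin{proof}
The event says that the rescaled spectrum has no point in $[0,x]$. This is a continuity set for
$\mathcal P$.
\end{proof}

\section{Conclusion and outlook}

We have shown that the short closed geodesics of a Brownian surface of large genus have the same
statistics as those of a random hyperbolic surface. The proof explains both features of the limit.
The constant $80=32\cdot\frac52$ combines the normalization of $\BS_g$ with the exponent
$\frac52(g-1)$ of map enumeration. The intensity comes from the linear part of \eqref{bci}, through
the ratio in Lemma~\ref{prod}(b). The quadratic part has relative order $1/g$ at most, and it only
contributes to the error terms.

Some questions remain. Our bounds for the number of short curves agree only up to a relative error
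$O(1/g)$, so they do not give the exact law of the spectrum for fixed $g$. For that one would have to
count shortest curves that touch themselves. We have also not proved that the mean of the rescaled
systole converges, which would require a tail bound uniform in $g$.

Finally, we let the number of faces tend to infinity before the genus. It is natural to expect the
same limit for quadrangulations with $N$ faces whenever $g\to\infty$ and $g=o(N)$. The recurrence of
Proposition~\ref{rec} is exact and could serve as a starting point, but Proposition~\ref{scaling}
would have to be made uniform in $g$.

\begin{thebibliography}{99}

\bibitem{BGL} S. Barazer, A. Giacchetto and M. Liu. Length spectrum of large genus random metric
maps. arXiv:2312.10517.

\bibitem{Bet} J. Bettinelli. The topology of scaling limits of positive genus random
quadrangulations. \emph{Ann. Probab.} 40 (2012), 1897--1944.

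\bibitem{BM} J. Bettinelli and G. Miermont. Compact Brownian surfaces II. Orientable surfaces.
arXiv:2212.12511.

\bibitem{BGGJ} O. Bodini, D. Gardy, B. Gittenberger and A. Jacquot. Enumeration of generalized $BCI$
lambda-terms. \emph{Electron. J. Combin.} 20(4) (2013), P30; arXiv:1305.0640.

\bibitem{BG} J. Bouttier and E. Guitter. On irreducible maps and slices. \emph{Combin. Probab.
Comput.} 23 (2014), 914--972.

\bibitem{BGM1} J. Bouttier, E. Guitter and G. Miermont. Bijective enumeration of planar bipartite
maps with three tight boundaries, or how to slice pairs of pants. \emph{Ann. H. Lebesgue} 5 (2022),
1035--1110.

\bibitem{BGM2} J. Bouttier, E. Guitter and G. Miermont. Enumeration of maps with tight boundaries and
the Zhukovsky transformation. arXiv:2406.13528.

\bibitem{BL} T. Budd and T. Lions. The tight length spectrum of large-genus random hyperbolic
surfaces with many cusps. arXiv:2506.02611.

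\bibitem{BZ} T. Budd and B. Zonneveld. Topological recursion of the Weil--Petersson volumes of
hyperbolic surfaces with tight boundaries. \emph{J. Math. Phys.} 65 (2024).

\bibitem{DVV} R. Dijkgraaf, H. Verlinde and E. Verlinde. Loop equations and Virasoro constraints in
non-perturbative two-dimensional quantum gravity. \emph{Nuclear Phys. B} 348 (1991), 435--456.

\bibitem{Ey} B. Eynard. \emph{Counting Surfaces}. Birkh\"auser, 2016.

\bibitem{FHS} M. Freedman, J. Hass and P. Scott. Closed geodesics on surfaces. \emph{Bull. London
Math. Soc.} 14 (1982), 385--391.

\bibitem{GIKM} S. Garoufalidis, A. Its, A. Kapaev and M. Mari\~no. Asymptotics of the instantons of
Painlev\'e I. \emph{Int. Math. Res. Not.} (2012), 561--606.

\bibitem{Gu} E. Guitter. Distance statistics in large toroidal maps. \emph{J. Stat. Mech.} (2010),
P04018.

\bibitem{JL} S. Janson and B. Louf. Unicellular maps vs. hyperbolic surfaces in large genus: simple
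closed curves. \emph{Ann. Probab.} 51 (2023), 899--929.

\bibitem{Ko} M. Kontsevich. Intersection theory on the moduli space of curves and the matrix Airy
function. \emph{Comm. Math. Phys.} 147 (1992), 1--23.

\bibitem{LX} K. Liu and H. Xu. Uniform asymptotics and the Weil--Petersson constant.
arXiv:2610.33752.

\bibitem{Mi} M. Mirzakhani. Growth of Weil--Petersson volumes and random hyperbolic surfaces of large
genus. \emph{J. Differential Geom.} 94 (2013), 267--300.

\bibitem{MP} M. Mirzakhani and B. Petri. Lengths of closed geodesics on random surfaces of large
genus. \emph{Comment. Math. Helv.} 94 (2019), 869--889.

\bibitem{MZ} M. Mirzakhani and P. Zograf. Towards large genus asymptotics of intersection numbers on
moduli spaces of curves. \emph{Geom. Funct. Anal.} 25 (2015), 1258--1289.

\bibitem{MT} L. Monk and J. Thomas. The tangle-free hypothesis on random hyperbolic surfaces.
\emph{Int. Math. Res. Not.} (2022), 18154--18185.

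\bibitem{No} P. Norbury. Counting lattice points in the moduli space of curves. \emph{Math. Res.
Lett.} 17 (2010), 467--481.

\bibitem{SW} C. Sormani and G. Wei. The covering spectrum of a compact length space.
\emph{J. Differential Geom.} 67 (2004), 35--77.

\bibitem{Tu} W. T. Tutte. A census of slicings. \emph{Canad. J. Math.} 14 (1962), 708--722.

\bibitem{Wa} Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen and R. Xia. Uniform large-genus
asymptotics of Weil--Petersson volumes. arXiv:2610.35492.

\bibitem{Wi} E. Witten. Two-dimensional gravity and intersection theory on moduli space.
\emph{Surveys in Differential Geometry} 1 (1991), 243--310.

\end{thebibliography}

\end{document}
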